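\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sbl}[thm]{Sublemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ee}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Forb}{\mathrm{Forbid}}

\begin{document}

\title{Forbidden sunflower kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

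\begin{abstract}
Let $r\ge 2$, let $\ee>0$, and let $0\le \ell<k\le n$ be integers with $\ell+r(k-\ell)\le(1-\ee)n$.
We show that if $\F\subseteq\binom{[n]}{k}$ contains no sunflower with $r$ petals whose kernel has exactly
$\ell$ elements, then, with $t\coloneqq\min\{\ell+1,k-\ell\}$,
\[ |\F|\le \Big(\frac{k-\ell}{n}\Big)^{ct}\binom{n}{k}, \]
where $c>0$ depends only on $r$ and $\ee$. This is best possible apart from the value of $c$. Thus it solves the
Duke--Erd\H{o}s problem up to a constant factor in the exponent, uniformly in $n,k,\ell$, and it extends the
Frankl--R\"{o}dl theorem to any number of petals.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{sec1}

Sunflowers have been a basic tool of extremal set theory since the 1960 paper of Erd\H{o}s and Rado \cite{ER60}.
Distinct sets $F_1,\dots,F_r$ form a \textit{sunflower with $r$ petals} if all their pairwise intersections are equal
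to one set $C$. This set is the \textit{kernel}, and the sets $F_i\setminus C$ are the \textit{petals}. Erd\H{o}s and Rado
conjectured that a family of $k$-element sets with no such sunflower has at most $C(r)^k$ members; see \cite{ALWZ21}
for the main advance towards this conjecture. (Throughout, $[n]\coloneqq\{1,\dots,n\}$, and $\binom{X}{k}$ is the
collection of $k$-element subsets of $X$.)

\subsection{The Duke--Erd\H{o}s problem and related results} \label{subsec1.1}

In 1977, Duke and Erd\H{o}s \cite{DE77} asked what happens when the ground set and the size of the kernel are
prescribed. For integers $r\ge2$ and $0\le\ell<k\le n$, let $\alpha_r(n,k,\ell)$ be the largest density
$|\F|/\binom{n}{k}$ of a family $\F\subseteq\binom{[n]}{k}$ that contains no sunflower with $r$ petals and kernel of
size $\ell$. The problem is to estimate $\alpha_r(n,k,\ell)$. The case $r=2$ is the forbidden intersection problem of
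Erd\H{o}s and S\'{o}s, and the case $\ell=0$ is the Erd\H{o}s matching problem.

Put $t\coloneqq\min\{\ell+1,k-\ell\}$. For fixed $k$ and $r$, the density $\alpha_r(n,k,\ell)$ has order $n^{-t}$, and
Frankl and F\"{u}redi \cite{FF87} found its asymptotics when $k\ge 2\ell+3$. Brada\v{c}, Buci\'{c} and Sudakov
\cite{BBS23} determined the dependence on $r$ for fixed $k$. Growing $k$ can be treated by the junta method of
Keller and Lifshitz \cite{KLi21} when $\ell$ is bounded. The widest range known to us is that of Kupavskii and Noskov
\cite{KN24}, who extended the Frankl--F\"{u}redi theorem to $n\ge f(r,\ell)\,k$ for a polynomial $f$.

These results do not apply when $n/k$ is bounded and $\ell$ is large. For $r=2$, and $\ell$ and $k-\ell$ proportional
to $n$, the theorem of Frankl and R\"{o}dl \cite{FR87} shows that the density is exponentially small. Keevash and Long
\cite{KLo17} gave another proof, and Dodos and Karamanlis \cite{DK23} obtained a subgaussian bound that also covers
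sparse sets and small intersections. For $r\ge3$, an exponential bound in this range implies the
Erd\H{o}s--Szemer\'{e}di conjecture \cite{ES78}, according to which a family of subsets of $[n]$ with no sunflower with
$r$ petals has at most $(2-c(r))^n$ members for large $n$. That conjecture was proved by Naslund and Sawin
\cite{NS17} for $r=3$ (see also \cite{Na20}), and recently by Buci\'{c}, He and Lee \cite{BHL26} for all $r$.
It places no condition on the kernel. As far as we know, the order of $\ln\alpha_r(n,k,\ell)$ for general $r$
has remained open when $k-\ell$ is proportional to $n$ and $\ell$ is unbounded.

\subsection{The main estimate} \label{subsec1.2}

A sunflower of the forbidden kind occupies $\ell+r(k-\ell)$ points. We find the order of $\ln\alpha_r(n,k,\ell)$
whenever this leaves a fixed proportion of the ground set uncovered.

\begin{thm} \label{main}
For every integer $r\ge2$ and every $0<\ee<1$ there is $c>0$ with the following property. Let $0\le\ell<k\le n$ be
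integers with $\ell+r(k-\ell)\le(1-\ee)n$, and set $t\coloneqq\min\{\ell+1,k-\ell\}$. Then
\begin{equation} \label{e1.1}
\Big(\frac{k-\ell}{n}\Big)^{4t}\le \alpha_r(n,k,\ell)\le\Big(\frac{k-\ell}{n}\Big)^{ct}.
\end{equation}
\end{thm}

For example, if $k=\lfloor n/2r\rfloor$, then $\alpha_r(n,k,\ell)=e^{-\Theta_r(\ell+1)}$ for all
$0\le\ell\le k/2$. The lower bound in \eqref{e1.1} comes from standard constructions. For $r=2$ sharper
upper bounds are known in many ranges, and the interest of the theorem lies in the case $r\ge3$.

Theorem \ref{main} is derived from a result about words. We say that $x^1,\dots,x^r\in[q]^k$ form an
\textit{$\ell$-sunflower} if their entries are all equal in exactly $\ell$ coordinates, and are pairwise distinct in each
of the other coordinates.

\begin{thm} \label{words}
There is an absolute constant $c_0>0$, and for every $r\ge2$ there is an integer $q_0=q_0(r)$, such that the following
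holds. Let $q\ge q_0$ and $0\le\ell<k$ be integers, and set $t\coloneqq\min\{\ell+1,k-\ell\}$. If $\A\subseteq[q]^k$
contains no $\ell$-sunflower, then
\begin{equation} \label{e1.2}
|\A|\le q^{\,k-c_0t/r}.
\end{equation}
\end{thm}

\begin{rem}
When the kernel is not much smaller than the petals, a family of density $\delta$ that is not too small contains a
proportion $(\delta/e)^{O(1)}$ of all sunflowers with the given kernel size. This is proved in Section \ref{sec7}.
A version of Theorem \ref{main} for biased measures appears in Section \ref{sec8}.
\end{rem}

\begin{rem}
We do not determine the best value of $c$, and we do not treat sunflowers that cover almost all of $[n]$.
As Section \ref{sec9} explains, the natural sharp form of \eqref{e1.1} would imply the Erd\H{o}s--Rado conjecture,
and the upper bound in \eqref{e1.1} is false for $\ee=0$.
\end{rem}

\subsection{Outline of the proof of Theorem \ref{words}} \label{subsec1.3}

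The plan resembles the algorithm of Dodos and Karamanlis \cite{DK23}, which refines that of Frankl and R\"{o}dl.
Their algorithm replaces a pair of families by sections, or by unions or intersections of sections. Its key feature is
that the moves have different prices. A move that uses up part of the forbidden value must produce a much larger
density increment than one that does not, and the prices are tuned to the sparsity. When no increment is available,
their ``widening lemma'' shows that an intersection of sections is large.

Our algorithm has the same shape. Fixing the entries in a set $S$ of coordinates uses up $|S|$ units of the kernel,
and we allow this only if the density grows by a factor $q^{\kappa|S|}$, where $\kappa$ is of order $1/r$. If there is no
such section, then Lemma \ref{l4.1} (the ``shrinking lemma'') shows that a certain intersection of $r$ unions of
sections is at least as dense as the family itself. This second move turns most of the coordinates into petal
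coordinates and costs nothing. It can therefore be repeated any number of times, and for this reason the saving in
\eqref{e1.2} does not deteriorate as $k/\ell$ grows. The algorithm stops when $k/\ell$ is at most a small power of $q$.

With three or more petals there is a new difficulty. A coordinate in which some, but not all, of the words agree
destroys the sunflower, so the $r$ unions must be made to overlap. To achieve this we remove many coordinates at once.
We show that the sets of coordinates that can be removed for one petal contain the support of a polynomial of low degree
(Lemma \ref{l3.1}), and we multiply $r$ such polynomials. Also, in contrast with \cite{DK23,FR87}, we do not widen
the forbidden value to an interval. We hit it exactly by working in four finite fields.

Several ingredients are borrowed. Lemma \ref{l3.1} is a dimension count in the tradition of \cite{CLP17,EG17}.
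It leads quickly to the Erd\H{o}s--Szemer\'{e}di conjecture; we have not compared it with the proof in \cite{BHL26},
and we claim no priority for it. The congruence in Fact \ref{f2.3} belongs to the Frankl--Wilson method
\cite{FW81} (see also \cite{He10}), and the use of sums of primes to remove divisibility conditions is due to
Keevash and Long \cite{KLo17}. Sublemma \ref{s4.2} is a form of the global hypercontractive inequality of Keevash,
Lifshitz, Long and Minzer \cite{KLLM24} (see also \cite{KLM23}), which was applied to the Duke--Erd\H{o}s problem in
\cite{KN24}. Our main contribution is the shrinking lemma and the reduction that it makes possible.

\section{Background material} \label{sec2}

\subsection{General notation} \label{subsec2.1}

The integer $r\ge2$ is fixed from now on, and all sunflowers have $r$ members. We set $\kappa\coloneqq\frac{1}{256r}$,
and we choose an integer $q_0=q_0(r)$ such that every $q\ge q_0$ satisfies
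\begin{equation} \label{e2.1}
q^{\kappa}\ge 100+\ln q \ \ \ \text{ and, consequently, } \ \ \ q^{1/32}\ge 16r^2.
\end{equation}
The letter $q$ always denotes an integer with $q\ge q_0$. For a finite set $I$, we write $\mu$ for the uniform
probability measure on $[q]^I$, and $x_J$ for the restriction of $x\in[q]^I$ to $J\subseteq I$.

\subsection{Families of words} \label{subsec2.2}

We extend the notion of an $\ell$-sunflower in $[q]^I$ to $\ell=|I|$, where it means a constant $r$-tuple.

\begin{defn}[Forbidden kernels]
For $0\le\ell\le|I|$, we write $\A\in\Forb(I,\ell)$ if $\A\subseteq[q]^I$ contains no $\ell$-sunflower.
In particular, only the empty family belongs to $\Forb(I,|I|)$.
\end{defn}

For $S\subseteq I$ and $w\in[q]^S$, the corresponding \textit{section} of $\A\subseteq[q]^I$ is
\[ \A_{S\to w}\coloneqq\{x_{I\setminus S}: x\in\A \text{ and } x_S=w\}\subseteq[q]^{I\setminus S}. \]
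A \textit{frame} $B$ assigns to each $j\in I$ pairwise disjoint sets $B^1_j,\dots,B^r_j\subseteq[q]$.
Given a frame $B$ and $J\subseteq I$, we put
\begin{equation} \label{e2.2}
\U_{J,B}(\A)\coloneqq\bigcap_{i=1}^r\ \bigcup_{w\in\prod_{j\in I\setminus J}B^i_j}\A_{I\setminus J\to w}\ \subseteq[q]^J.
\end{equation}

\begin{fact} \label{f2.2}
Let $\A\in\Forb(I,\ell)$.
\begin{enumerate}
\item[(i)] If $|S|\le\ell$ and $w\in[q]^S$, then $\A_{S\to w}\in\Forb(I\setminus S,\ell-|S|)$.
\item[(ii)] If $|J|\ge\ell$ and $B$ is a frame, then $\U_{J,B}(\A)\in\Forb(J,\ell)$.
\item[(iii)] If $\ell<|I|$, then $\mu(\A)\le\frac{r-1}{q}\le q^{-1/2}$.
\end{enumerate}
\end{fact}

\begin{proof}
For (i), append $w$ to each member of a sunflower in the section. For (ii), extend the $i$-th member of a sunflower in
$\U_{J,B}(\A)$ to a word of $\A$ whose entry at each $j\notin J$ lies in $B^i_j$. For (iii), fix a set of $\ell$ coordinates,
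and consider the map that adds $1$ modulo $q$ to all the other entries. Its orbits have size $q$, and any $r$ distinct
words in one orbit form an $\ell$-sunflower.
\end{proof}

\subsection{Polynomials on the cube} \label{subsec2.3}

Let $p$ be a prime. Every function $P$ from the subsets of $[N]$ to $\mathbb{F}_p$ has a unique expansion
\begin{equation} \label{e2.3}
P(D)=\sum_{S\subseteq D}c_S, \ \ \ \text{ where } \ \ \ c_S=\sum_{D\subseteq S}(-1)^{|S\setminus D|}P(D).
\end{equation}
We regard $P$ as a multilinear polynomial in the indicator vector of $D$. Its degree is the largest $|S|$ with
$c_S\neq0$. The degree of a product is at most the sum of the degrees.

\begin{fact} \label{f2.3}
Let $P$ be as above, with $P(\emptyset)\neq0$ and with degree $d$.
\begin{enumerate}
\item[(i)] Let $0<\theta\le\frac12$, and let $D$ omit each element of $[N]$ independently with probability $\theta$.
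Then $\Prob\big(P(D)\neq0\big)\ge\theta^d$.
\item[(ii)] Suppose that $d<p$, that $m$ is a positive multiple of $p$, and that $Y\subseteq[N]$ has size $m+p-1$.
Then $P(D)\neq0$ for some $D\in\binom{Y}{m}$.
\end{enumerate}
\end{fact}

\begin{proof}
(i) Take $S$ with $|S|=d$ and $c_S\ne0$. After $D\setminus S$ is fixed, $P$ becomes a polynomial in $D\cap S$ whose top
coefficient is still $c_S$. So it is nonzero for some value of $D\cap S$, and each value has probability at least $\theta^d$.

(ii) A set $S\subseteq Y$ with $|S|=s<p$ lies in $\binom{m+p-1-s}{p-1}$ members of $\binom{Y}{m}$. By Lucas' theorem,
this number is $1$ modulo $p$ if $s=0$, and it is $0$ modulo $p$ otherwise. Hence the sum of $P$ over $\binom{Y}{m}$
equals $P(\emptyset)$.
\end{proof}

\subsection{Chernoff bounds} \label{subsec2.4}

If $X$ is a binomial random variable with mean $\nu>0$, and $0\le s\le\nu$, then
\begin{equation} \label{e2.4}
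\Prob\big(X\notin[\nu/2,2\nu]\big)\le2e^{-\nu/8} \ \ \ \text{ and } \ \ \ \Prob\big(|X-\nu|>s\big)\le 2e^{-s^2/(3\nu)}.
\end{equation}

\subsection{Sums of primes} \label{subsec2.5}

The following is a weak form of the three primes theorem with almost equal summands; see \cite{BH98}.

\begin{fact} \label{f2.4}
There is an absolute integer constant $\ell_0\ge32$ such that every odd integer $M\ge\ell_0/2$ is the sum of three primes that
lie between $M/4$ and $M/2$.
\end{fact}

\section{Forbidding large kernels} \label{sec3}

In this section we bound the families on which the algorithm terminates. We first prove two lemmas, the second of which
is used again in Section \ref{sec4}.

Let $L\ge2$ and $N,h\ge1$ be integers, let $p$ be a prime, and let $\Z\subseteq[L]^N$. For $y,z\in[L]^N$ put
$\mathrm{diff}(y,z)\coloneqq\{j:y_j\neq z_j\}$. Call $z\in\Z$ \textit{regular} if there is a polynomial $P$ over
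$\mathbb{F}_p$, of degree less than $h$, such that $P(\emptyset)\neq0$ and every $D$ with $P(D)\neq0$ equals
$\mathrm{diff}(y,z)$ for some $y\in\Z$. The other members of $\Z$ are \textit{exceptional}.

\begin{lem} \label{l3.1}
Every $\Z\subseteq[L]^N$ has at most $\binom{N}{h}L^{N-h}$ exceptional members.
\end{lem}

\begin{proof}
Let $e_1,\dots,e_L$ be the standard basis of $\mathbb{F}_p^L$. Set $g_1\coloneqq e_1$, and $g_a\coloneqq e_a-e_1$ for
$a\ge2$. The functions $g_{a_1}\otimes\dots\otimes g_{a_N}$ form a basis of the space of $\mathbb{F}_p$-valued functions on $[L]^N$.
Let $W$ be the span of those with fewer than $h$ factors equal to $g_1$. The codimension of $W$ is at most
$\binom{N}{h}L^{N-h}$. The entries of $g_a$ add up to zero for $a\ge2$, and so
\begin{equation} \label{e3.1}
\sum_{y:\ \mathrm{diff}(y,z)\subseteq S}f(y)=0 \ \ \ \text{ for all } f\in W,\ z\in[L]^N \text{ and } |S|\ge h.
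\end{equation}
Let $V$ consist of the functions in $W$ that vanish outside $\Z$, and let $\Z_0$ be the set of points of $\Z$ at which
all members of $V$ vanish. Then $|\Z|-\operatorname{codim}W\le\dim V\le|\Z|-|\Z_0|$, so that
$|\Z_0|\le\binom{N}{h}L^{N-h}$.

Now let $z\in\Z\setminus\Z_0$. Choose $f\in V$ with $f(z)\neq0$, and define
\[ P(D)\coloneqq(-1)^{|D|}\sum_{y:\ \mathrm{diff}(y,z)=D}f(y). \]
By \eqref{e2.3}, the coefficient $c_S$ of $P$ is $(-1)^{|S|}$ times the sum in \eqref{e3.1}. Hence $P$ has degree less
than $h$. Since $P(\emptyset)=f(z)$ and $f$ is supported on $\Z$, the point $z$ is regular.
\end{proof}

The next lemma combines $r$ of these polynomials. It allows the coordinates to be grouped into blocks, so the degree
does not depend on $|I|$.

\begin{lem} \label{l3.2}
Let $p$ be a prime, let $h,N$ be positive integers with $N\le hq^{1/4}$, and let $\pi\colon I\to[N]$ be any map.
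Let $\A\subseteq[q]^I$ satisfy $\mu(\A)\ge q^{-h/2}$. Then there is a frame $B$ such that, for at least half of the
words $x\in\A$, there is a polynomial $P_x$ over $\mathbb{F}_p$ of degree at most $r(h-1)$ with $P_x(\emptyset)\neq0$ and
\begin{equation} \label{e3.2}
P_x(D)\neq0 \ \ \Longrightarrow \ \ x_J\in\U_{J,B}(\A), \ \text{ where } J=\pi^{-1}([N]\setminus D).
\end{equation}
\end{lem}

\begin{proof}
Set $L\coloneqq\lfloor q/r\rfloor$. Independently for each $j\in I$, we construct random symbols $u_j^{i,a}\in[q]$, where
$i\in[r]$ and $a\in[L-1]$. Draw independent uniform $v_1,\dots,v_{L-1}\in[q]$, and let $\iota(a)$ be the least $a'$ with
$v_{a'}=v_a$. Draw an independent uniformly random injection $\varphi\colon[r]\times[L-1]\to[q]$, and set
$u_j^{i,a}\coloneqq\varphi(i,\iota(a))$. The sets $B_j^i\coloneqq\{u_j^{i,a}:a\in[L-1]\}$ form a frame. For each fixed $i$,
the sequence $(u_j^{i,a})_a$ has the same pattern of equalities as $(v_a)_a$, and it is uniform given this pattern.
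Its terms are therefore independent and uniform.

Let $x\in[q]^I$ be uniform and independent of these symbols, and put $u_j^{i,L}\coloneqq x_j$ for all $i,j$. Define
\[ \Phi^i\colon[L]^N\to[q]^I, \ \ \ \Phi^i(z)_j\coloneqq u_j^{i,z_{\pi(j)}}, \ \ \ \text{ and } \ \ \
\Z^i\coloneqq(\Phi^i)^{-1}(\A). \]
Each $\Phi^i$ sends $z^*\coloneqq(L,\dots,L)$ to $x$. For fixed $i$, all the symbols $u_j^{i,a}$ with $j\in I$ and $a\in[L]$
are independent and uniform. So the distribution of $\Z^i$ is invariant under permutations of $[L]$ applied
separately in the $N$ coordinates. These permutations preserve the sets $\mathrm{diff}(y,z)$ and act transitively on
$[L]^N$. Hence, by Lemma \ref{l3.1} and \eqref{e2.1}, the probability that $z^*$ is an exceptional member of $\Z^i$ is at most
\[ \binom{N}{h}L^{-h}\le\Big(\frac{eN}{hL}\Big)^h\le\big(2er\,q^{-3/4}\big)^h\le\frac{q^{-h/2}}{2r}\le\frac{\mu(\A)}{2r}. \]
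Consequently, we can fix the symbols $u_j^{i,a}$ with $a<L$, and with them the frame $B$, so that for at least half of the
words $x\in\A$ the point $z^*$ is a regular member of each of $\Z^1,\dots,\Z^r$.

For such an $x$, let $P_x$ be the product of the $r$ polynomials that witness this. If $P_x(D)\neq0$, then for every $i$
there is $y\in\Z^i$ with $\mathrm{diff}(y,z^*)=D$. The word $\Phi^i(y)\in\A$ agrees with $x$ on $J$, and its entry at each
$j\notin J$ lies in $B_j^i$. This proves \eqref{e3.2}.
\end{proof}

\begin{prop} \label{p3.3}
Let $\ell\ge\ell_0$, let $2\ell\le|I|\le\ell q^{2\kappa}$, and let $\A\in\Forb(I,\ell)$. Then $\mu(\A)<q^{-2\kappa\ell}$.
\end{prop}

\begin{proof}
Set $m\coloneqq|I|-\ell\ge\ell$. By Bertrand's postulate there is an odd prime $p_4$ with $\ell/16<p_4\le\ell/8$.
Choose an odd integer $M\equiv m \pmod{p_4}$ with $\ell/2\le M<\ell/2+2p_4$; note that $M<3\ell/4$. Write
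$M=p_1+p_2+p_3$ as in Fact \ref{f2.4}. Put $m_i\coloneqq p_i$ for $i\le3$, and $m_4\coloneqq m-M$. Then the $m_i$ are positive, and
\[ m=m_1+m_2+m_3+m_4, \ \ \ \ p_i\mid m_i \ \ \ \text{ and } \ \ \ \ell/16<p_i\le\ell/2. \]

Suppose that $\mu(\A)\ge q^{-2\kappa\ell}$. Starting from $I_0\coloneqq I$ and $\A_0\coloneqq\A$, we construct for
$i=1,\dots,4$ a set $I_i$ and a family $\A_i$ with
\begin{equation} \label{e3.3}
|I_i|=|I_{i-1}|-m_i, \ \ \ \ \A_i\in\Forb(I_i,\ell) \ \ \ \text{ and } \ \ \ \mu(\A_i)\ge q^{-2(i+1)\kappa\ell}.
\end{equation}
This is a contradiction, because $|I_4|=\ell$ and $\A_4$ is nonempty.

Set $h\coloneqq\lceil\ell/(16r)\rceil$. At stage $i$ we have $\mu(\A_{i-1})\ge q^{-8\kappa\ell}\ge q^{-h/2}$ and, by \eqref{e2.1},
$|I_{i-1}|\le16rhq^{2\kappa}\le hq^{1/4}$. Identify $I_{i-1}$ with $[N]$, and apply Lemma \ref{l3.2} to $\A_{i-1}$, with the
prime $p_i$ and with $\pi$ the identity. The polynomials $P_x$ have degree at most $r(h-1)<\ell/16<p_i$. Since
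$|I_{i-1}|\ge m_i+\ell$, we may fix $Y\subseteq I_{i-1}$ of size $m_i+p_i-1$. By Fact \ref{f2.3}(ii), each $P_x$ is nonzero at
some $D\in\binom{Y}{m_i}$. Choose the set $D$ that serves the most words $x$, and put $I_i\coloneqq I_{i-1}\setminus D$ and
$\A_i\coloneqq\U_{I_i,B}(\A_{i-1})$. By Fact \ref{f2.2}(ii), $\A_i\in\Forb(I_i,\ell)$. A projection does not decrease the measure of a set,
so \eqref{e3.2} gives
\[ \frac{\mu(\A_{i-1})}{\mu(\A_i)}\le2\binom{|Y|}{p_i-1}\le2\Big(\frac{2e|I|}{\ell}\Big)^{\ell/2}
\le2\big(2eq^{2\kappa}\big)^{\ell/2}\le q^{2\kappa\ell}. \]
Thus \eqref{e3.3} holds.
\end{proof}

\section{The shrinking lemma} \label{sec4}

Following \cite{KLM23}, we call a nonempty family $\A\subseteq[q]^I$ \textit{global} if
\begin{equation} \label{e4.1}
\mu(\A_{S\to w})\le q^{\kappa|S|}\,\mu(\A) \ \ \ \text{ for all } S\subseteq I \text{ and } w\in[q]^S.
\end{equation}
Throughout this section, $\theta\coloneqq q^{-\kappa}$.

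\begin{lem}[Shrinking lemma] \label{l4.1}
Let $\A\subseteq[q]^I$ be global, with $\mu(\A)=q^{-\Delta}$. Assume that $\Delta\ge\frac12$ and $|I|\ge\Delta q^{2\kappa}$.
Then there are a set $J\subseteq I$ and a frame $B$ such that
\begin{equation} \label{e4.2}
\frac{\theta|I|}{4}\le|J|\le4\theta|I| \ \ \ \text{ and } \ \ \ \mu\big(\U_{J,B}(\A)\big)\ge\mu(\A)^{7/8}.
\end{equation}
\end{lem}

Lemma \ref{l3.2} alone would give such a family with a small loss of measure. The loss is outweighed by the fact that
a global family spreads out when it is projected to a random set of coordinates. To state this, let $\E_S$ denote the
operator that averages a function on $[q]^I$ over the coordinates in $S$. Norms are taken with respect to $\mu$.

\begin{sbl} \label{s4.2}
Let $\A\subseteq[q]^I$ be global, let $0\le\rho\le2\theta$, and let $J$ contain each element of $I$ independently with
probability $\rho$. Then the expected value of\, $\|\E_{I\setminus J}\mathbf{1}_\A\|_2^2$ is at most $\mu(\A)^{5/4}$.
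\end{sbl}

The sublemma is proved in Subsection \ref{subsec4.1}.

\begin{proof}[Proof of Lemma \emph{\ref{l4.1}}]
Set $\delta\coloneqq\mu(\A)$, $h\coloneqq\lceil2\Delta\rceil$ and $N\coloneqq\lfloor hq^{1/4}\rfloor$. Then $\delta\ge q^{-h/2}$,
$N\ge\Delta q^{2\kappa}$ and $r(h-1)\le2r\Delta$. For every $\pi\colon I\to[N]$, let $B(\pi)$ be the frame given by
Lemma \ref{l3.2} with $p=2$.

Choose $\pi$ uniformly at random. Independently, let $D\subseteq[N]$ omit each element independently with probability
$\theta$. Put $J\coloneqq\pi^{-1}([N]\setminus D)$ and
\[ g\coloneqq\delta^{-1}\,\mu\big(\{x\in\A: x_J\in\U_{J,B(\pi)}(\A)\}\big)\in[0,1]. \]
By \eqref{e3.2} and Fact \ref{f2.3}(i), applied for each fixed $\pi$ and $x$,
\begin{equation} \label{e4.3}
\E[g]\ge\tfrac12\,\theta^{2r\Delta}=\tfrac12\,\delta^{1/128}.
\end{equation}

Set $\rho\coloneqq1-|D|/N$. Given $D$, the set $J$ contains each element of $I$ independently with probability $\rho$.
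Let $\mathcal{E}$ be the event that $\theta/2\le\rho\le2\theta$ and $\theta|I|/4\le|J|\le4\theta|I|$. Two applications of
\eqref{e2.4} give
\begin{equation} \label{e4.4}
1-\Prob(\mathcal{E})\le2e^{-\theta N/8}+2e^{-\theta|I|/16}\le4e^{-\Delta q^{\kappa}/16}\le\tfrac14\,\delta^{1/128},
\end{equation}
where the last inequality uses \eqref{e2.1} and $\Delta\ge\frac12$.

Let $\delta'$ be the largest value of $\mu\big(\U_{J,B(\pi)}(\A)\big)$ on the event $\mathcal{E}$. The condition that defines $g$
depends only on $x_J$, so the Cauchy--Schwarz inequality gives
$g\le\delta^{-1}\sqrt{\delta'}\,\|\E_{I\setminus J}\mathbf{1}_\A\|_2$ on $\mathcal{E}$. We combine this with \eqref{e4.3} and
\eqref{e4.4}, and we apply Sublemma \ref{s4.2} conditionally on $D$, to obtain
\[ \tfrac14\,\delta^{1/128}\le\E[g\mathbf{1}_{\mathcal{E}}]
\le\delta^{-1}\sqrt{\delta'}\ \E\big[\mathbf{1}_{\{\rho\le2\theta\}}\|\E_{I\setminus J}\mathbf{1}_\A\|_2^2\big]^{1/2}
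\le\delta^{-3/8}\sqrt{\delta'}. \]
Therefore $\delta'\ge\frac1{16}\delta^{49/64}$. Since $\delta^{7/64}\le q^{-7/128}\le\frac1{16}$, it follows that
$\delta'\ge\delta^{7/8}$.
\end{proof}

\subsection{Proof of Sublemma \ref{s4.2}} \label{subsec4.1}

Write $\partial_j\coloneqq\mathrm{Id}-\E_{\{j\}}$, and set
\[ \partial_S\coloneqq\prod_{j\in S}\partial_j, \ \ \ \ T^S_\rho\coloneqq\prod_{j\in S}\big(\E_{\{j\}}+\rho\,\partial_j\big)
\ \ \ \text{ and } \ \ \ T_\rho\coloneqq T_\rho^I. \]
The following inequality is a variant of one in \cite{KLLM24}.

\begin{fact} \label{f4.3}
For every function $f$ from $[q]^I$ to a Euclidean space $H$,
\begin{equation} \label{e4.5}
\E_I|T_\rho f|^4\le\sum_{S\subseteq I}(3\rho^4)^{|S|}\,\E_S\Big[\big(\E_{I\setminus S}|T^{I\setminus S}_{2\rho}\partial_Sf|^2\big)^2\Big].
\end{equation}
\end{fact}

\begin{proof}
Suppose first that $|I|=1$, and write $f=a+g$ with $a$ constant and $\E g=0$. Expanding, and using
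$4\rho^3|a||g|^3\le2\rho^2|a|^2|g|^2+2\rho^4|g|^4$, we get
\[ \E|a+\rho g|^4\le|a|^4+8\rho^2|a|^2\,\E|g|^2+3\rho^4\,\E|g|^4\le\big(|a|^2+4\rho^2\,\E|g|^2\big)^2+3\rho^4\,\E|g|^4, \]
which is \eqref{e4.5}. In general we use induction. Fix $j\in I$ and put $I'\coloneqq I\setminus\{j\}$. The one-dimensional
case, applied in the coordinate $j$, gives
\[ \E_I|T_\rho f|^4\le\E_{I'}\Big[\big(\E_{\{j\}}|T_\rho^{I'}T_{2\rho}^{\{j\}}f|^2\big)^2\Big]
+3\rho^4\,\E_{\{j\}}\E_{I'}|T_\rho^{I'}\partial_jf|^4. \]
In the first term, apply the inductive hypothesis to $T^{\{j\}}_{2\rho}f$, viewed as a function on $[q]^{I'}$ with values in
$L^2([q];H)$. This yields the summands of \eqref{e4.5} with $j\notin S$. In the second term, apply it to $\partial_jf$ for each
value of $x_j$. This yields the summands with $j\in S$.
\end{proof}

Now let $f\coloneqq\mathbf{1}_\A$ and $\delta\coloneqq\mu(\A)$. We have $\partial_Sf=\sum_{R\subseteq S}(-1)^{|R|}\E_Rf$. For
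$R\subseteq S$, the values of $\E_{I\setminus S}\E_Rf$ are measures of sections of $\A$ at $S\setminus R$. Hence \eqref{e4.1} gives
$\E_{I\setminus S}(\E_Rf)^2\le\E_{I\setminus S}\E_Rf\le\theta^{-|S|}\delta$. Since $T_{2\rho}^{I\setminus S}$ is a contraction on
$L^2([q]^{I\setminus S})$, the triangle inequality shows that
\begin{equation} \label{e4.6}
\E_{I\setminus S}|T^{I\setminus S}_{2\rho}\partial_Sf|^2\le(4/\theta)^{|S|}\,\delta \ \ \ \text{ for every value of } x_S.
\end{equation}
Consider the orthogonal decomposition $f=\sum_{R\subseteq I}f_R$, where $f_R\coloneqq\partial_R\E_{I\setminus R}f$. The function
$T^{I\setminus S}_{2\rho}\partial_Sf_R$ equals $(2\rho)^{|R\setminus S|}f_R$ if $S\subseteq R$, and it vanishes otherwise. By
\eqref{e4.5} and \eqref{e4.6},
\[ \|T_\rho f\|_4^4\le\delta\sum_{S\subseteq I}\Big(\frac{12\rho^4}{\theta}\Big)^{|S|}\|T^{I\setminus S}_{2\rho}\partial_Sf\|_2^2
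=\delta\sum_{R\subseteq I}\Big(\frac{12\rho^4}{\theta}+4\rho^2\Big)^{|R|}\|f_R\|_2^2\le\delta^2, \]
because $\rho\le2\theta$ and $\theta\le\frac1{100}$. Finally, $\E_{I\setminus J}$ is an orthogonal projection whose average over
$J$ is $T_\rho$. By H\"{o}lder's inequality, the expected value in the sublemma is therefore
\[ \langle f,T_\rho f\rangle\le\|f\|_{4/3}\,\|T_\rho f\|_4\le\delta^{3/4}\,\delta^{1/2}. \]
This completes the proof of Sublemma \ref{s4.2}.

\section{The algorithm} \label{sec5}

The algorithm keeps a set $I$ of coordinates, a forbidden kernel size $a$, and a family $\A\subseteq[q]^I$.

\bigskip
\hrule
\smallskip
\noindent\textbf{Algorithm.}
\smallskip
\hrule
\medskip

\noindent\textbf{Input:} integers $\ell\ge1$ and $k\ge2\ell$, and $\A_{\mathrm{init}}\in\Forb([k],\ell)$ with
$\mu(\A_{\mathrm{init}})\ge q^{-\kappa\ell/2}$.

\noindent\textbf{Output:} $I^*,a^*,\A^*$.

\smallskip
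\noindent\textbf{Initialize:} $I\leftarrow[k]$, $a\leftarrow\ell$, $\A\leftarrow\A_{\mathrm{init}}$.

\smallskip
\noindent\textbf{Step 1:} If $|I|\le aq^{2\kappa}$, then output $I,a,\A$ and stop. Otherwise go to Step 2.

\smallskip
\noindent\textbf{Step 2:} If $\A$ is global, go to Step 3. Otherwise choose $S,w$ with
$\mu(\A_{S\to w})>q^{\kappa|S|}\mu(\A)$, set $\A\leftarrow\A_{S\to w}$, $I\leftarrow I\setminus S$, $a\leftarrow a-|S|$,
and return to Step 1.

\smallskip
\noindent\textbf{Step 3:} Take $J,B$ from Lemma \ref{l4.1}, set $\A\leftarrow\U_{J,B}(\A)$, $I\leftarrow J$,
and return to Step 1.
\medskip
\hrule
\bigskip

\begin{lem} \label{l5.1}
The algorithm is well defined and terminates. Whenever it reaches Step~$1$, we have $a\ge\ell/2$ and
\begin{equation} \label{e5.1}
\A\in\Forb(I,a), \ \ \ \ |I|\ge2a \ \ \ \text{ and } \ \ \ \mu(\A)\ge q^{-\kappa(a-\ell/2)}.
\end{equation}
\end{lem}

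\begin{proof}
The assertions hold initially. We check that each move preserves them and decreases $|I|$.

In a move of Step 2, the set $S$ is nonempty and $1\ge\mu(\A_{S\to w})>q^{-\kappa(a-|S|-\ell/2)}$. This gives the new
lower bound for the measure, and it shows that $a-|S|\ge\ell/2$. In particular Fact \ref{f2.2}(i) applies.
Also $|I|-|S|\ge2(a-|S|)$.

In Step 3, the family $\A$ is global and $|I|>aq^{2\kappa}$. Write $\mu(\A)=q^{-\Delta}$. Then $\Delta\ge\frac12$ by
Fact \ref{f2.2}(iii), and $\Delta\le a$ by \eqref{e5.1}. So Lemma \ref{l4.1} applies. By \eqref{e4.2} and \eqref{e2.1}, we have
$2a\le aq^{\kappa}/4\le|J|<|I|$, and the measure does not decrease. By Fact \ref{f2.2}(ii), the new family belongs to
$\Forb(J,a)$.
\end{proof}

\section{Proof of Theorem \ref*{words}} \label{sec6}

Set $c_0\coloneqq\min\{\frac1{1024},\frac1{4\ell_0}\}$, and let $\A\in\Forb([k],\ell)$. We must show that
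$\mu(\A)\le q^{-c_0t/r}$.

\subsection*{Case 1: $k\ge2\ell$}
If $\ell<2\ell_0$, then $t\le2\ell_0$, and Fact \ref{f2.2}(iii) gives $\mu(\A)\le q^{-1/2}\le q^{-c_0t}$.

Let $\ell\ge2\ell_0$, and suppose that $\mu(\A)\ge q^{-\kappa\ell/2}$. We run the algorithm on $\A$. By Lemma \ref{l5.1},
its output satisfies
\[ a^*\ge\ell_0, \ \ \ \ 2a^*\le|I^*|\le a^*q^{2\kappa}, \ \ \ \ \A^*\in\Forb(I^*,a^*) \ \ \text{ and } \ \
\mu(\A^*)\ge q^{-\kappa a^*}. \]
This contradicts Proposition \ref{p3.3}. Hence $\mu(\A)<q^{-\kappa\ell/2}\le q^{-\kappa t/4}\le q^{-c_0t/r}$.

\subsection*{Case 2: $k<2\ell$}
Here $t=k-\ell$. Fix a set $S$ of $\ell-t$ coordinates. By averaging, some section $\A_{S\to w}$ has measure at least
$\mu(\A)$. This section has $2t$ coordinates and, by Fact \ref{f2.2}(i), it contains no $t$-sunflower. Case 1 gives
$\mu(\A)\le q^{-c_0t/r}$, and the proof is complete.

\section{Supersaturation} \label{sec7}

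We now return to families of sets. Let $X$ be a set of size $n$. For $\F\subseteq\binom{X}{k}$ put
$d(\F)\coloneqq|\F|/\binom{n}{k}$ and, if $\F$ is nonempty,
\[ \lambda(\F)\coloneqq1+\ln\frac{1}{d(\F)}. \]
Let $1\le m\le k$ with $k+(r-1)m\le n$. Choose pairwise disjoint sets $C,P_1,\dots,P_r\subseteq X$ of sizes $k-m,m,\dots,m$
uniformly at random. We write $\sigma_m(\F)$ for the probability that $C\cup P_i\in\F$ for all $i\in[r]$.

\begin{thm} \label{t7.1}
For every $\ee>0$ there is $K=K(r,\ee)$ with the following property. Let $m\ge1$ satisfy $k-m\ge\ee m$ and
$n-k-(r-1)m\ge\ee m$. Then every nonempty $\F\subseteq\binom{X}{k}$ with $\lambda(\F)\le m/K$ satisfies
\[ \sigma_m(\F)\ge e^{-K\lambda(\F)}. \]
\end{thm}

For $\mathbf{P}=(P_1,\dots,P_r)$ as above, set $X_{\mathbf{P}}\coloneqq X\setminus(P_1\cup\dots\cup P_r)$ and
\[ \F_{\mathbf{P}}\coloneqq\Big\{C\in\binom{X_{\mathbf{P}}}{k-m}: C\cup P_i\in\F \text{ for all } i\in[r]\Big\}. \]
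If $C_1,\dots,C_r$ form a sunflower in $\F_{\mathbf{P}}$, then $C_1\cup P_1,\dots,C_r\cup P_r$ form a sunflower in $\F$ with
the same kernel. Consequently, whenever the terms are defined,
\begin{equation} \label{e7.1}
\sigma_m(\F)=\E_{\mathbf{P}}\,d(\F_{\mathbf{P}}) \ \ \ \text{ and } \ \ \
\sigma_{m+m'}(\F)\ge\E_{\mathbf{P}}\,\sigma_{m'}(\F_{\mathbf{P}}).
\end{equation}

\begin{lem} \label{l7.2}
There is an integer $K_1=K_1(r)$ with the following property. Let $\F\subseteq\binom{X}{k}$ be nonempty, and let $u,b$ be
positive integers with $u\ge K_1\lambda(\F)$ and $2q_0ub\le\min\{k,n-k\}$. Then $\sigma_{ub}(\F)\ge2e^{-K_1u}$.
\end{lem}

\begin{proof}
Choose, uniformly at random, pairwise disjoint subsets of $X$: a set $W$ of size $k-2ub$, and sets $V_{j,s}$ of size $b$
for $j\in[2u]$ and $s\in[q_0]$. For $x\in[q_0]^{2u}$ put $\Psi(x)\coloneqq W\cup\bigcup_jV_{j,x_j}$, and let
$\A\coloneqq\Psi^{-1}(\F)$. Each $\Psi(x)$ is a uniformly random $k$-set, so the expected value of $\mu(\A)$ is $d(\F)$.
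Hence, with probability at least $d(\F)/2$,
\[ \mu(\A)\ge d(\F)/2\ge e^{-u/K_1}>q_0^{-c_0u/r}, \]
provided that $K_1$ is large enough. In that event $\A$ contains a $u$-sunflower, by Theorem~\ref{words}. There are at most
$q_0^{2ru}$ ordered $u$-sunflowers in $[q_0]^{2u}$, and each of them is mapped into $\F$ with probability exactly
$\sigma_{ub}(\F)$. Therefore $\sigma_{ub}(\F)\ge e^{-u/K_1}q_0^{-2ru}\ge2e^{-K_1u}$ for large $K_1$.
\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{t7.1}}]
Set $s\coloneqq\lceil2q_0/\ee\rceil$, and put
\[ u_i\coloneqq\lceil K_1\lambda(\F)\rceil\,(2K_1^2)^{i-1} \ \text{ for } i\in[s], \ \ \ \text{ and } \ \ \ R\coloneqq2K_1^2u_s. \]
Then $u_1+\dots+u_s\le R\le K_2\lambda(\F)$ for some $K_2=K_2(r,\ee)$. We take $K\coloneqq\max\{2s,3K_1\}K_2$, so that
$m\ge2sR$. Define
\[ b_i\coloneqq\Big\lfloor\frac{m-R}{su_i}\Big\rfloor\ge1 \ \text{ for } i\in[s], \ \ \ \
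u_{s+1}\coloneqq m-\sum_{i=1}^su_ib_i \ \ \ \text{ and } \ \ \ b_{s+1}\coloneqq1. \]
Then $R\le u_{s+1}\le2R$. Moreover $m=\sum_{i=1}^{s+1}u_ib_i$, and $2q_0u_ib_i\le\ee m$ for all $i\le s+1$.

We apply Lemma \ref{l7.2} with $(u_i,b_i)$ for $i=1,\dots,s+1$ in turn, starting from $\F$. Suppose that the current family
$\G$ satisfies $u_i\ge K_1\lambda(\G)$. Its members have size at least $k-m\ge\ee m$, and their complements in the current
ground set have size at least $n-k-(r-1)m\ge\ee m$. So the lemma applies. By \eqref{e7.1}, a proportion at least
$e^{-K_1u_i}$ of the tuples $\mathbf{P}$ of $u_ib_i$-sets satisfy $d(\G_{\mathbf{P}})\ge e^{-K_1u_i}$. For these tuples we have
$K_1\lambda(\G_{\mathbf{P}})\le2K_1^2u_i\le u_{i+1}$ if $i\le s$, and we continue with $\G_{\mathbf{P}}$. The inequality in
\eqref{e7.1} now gives
\[ \sigma_m(\F)\ge e^{-K_1(u_1+\dots+u_{s+1})}\ge e^{-3K_1R}\ge e^{-K\lambda(\F)}. \qedhere \]
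\end{proof}

\section{The main estimate and an extension} \label{sec8}

\begin{proof}[Proof of the upper bound in Theorem \emph{\ref{main}}]
Let $\F\subseteq\binom{[n]}{k}$ be a nonempty family that contains no sunflower with kernel of size $\ell$. Put $m\coloneqq k-\ell$,
and let $v\coloneqq n-\ell-rm$ be the number of points that such a sunflower would leave uncovered. By hypothesis,
$v\ge\ee n\ge\ee m$. Below, $c_1,c_2,\dots$ are positive constants that depend only on $r$ and $\ee$.

\subsection*{Case 1: $v\ge2q_0m$}
Set $q\coloneqq\lfloor v/(2m)\rfloor\ge q_0$, $\ell'\coloneqq\min\{\ell,m\}$ and $k'\coloneqq\ell'+m$. Then
$\min\{\ell'+1,m\}=t$ and $\ell-\ell'+k'q\le n$. Choose at random a set $W\subseteq[n]$ of size $\ell-\ell'$, and distinct
points $p_{j,s}\in[n]\setminus W$ for $j\in[k']$ and $s\in[q]$. The words $x\in[q]^{k'}$ with
$W\cup\{p_{j,x_j}:j\in[k']\}\in\F$ form a family with no $\ell'$-sunflower, and the expected measure of this family is
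$d(\F)$. By Theorem \ref{words},
\begin{equation} \label{e8.1}
d(\F)\le\Big\lfloor\frac{v}{2m}\Big\rfloor^{-c_0t/r}.
\end{equation}
Note that \eqref{e8.1} uses only the assumption $v\ge2q_0m$. Since
$q\ge\max\{2,\frac{\ee n}{4m}\}\ge(n/m)^{c_1}$, the desired bound follows.

\subsection*{Case 2: $v<2q_0m$}
Now $n/m\le2q_0/\ee$, so it suffices to prove that $\ln(1/d(\F))\ge c_2t$. A uniformly random sunflower with kernel of size
$\ell$ always has a member outside $\F$, which gives $d(\F)\le1-1/r$ and $\ln(1/d(\F))\ge\lambda(\F)/(r+1)$.
It is therefore enough to show that
\begin{equation} \label{e8.2}
\lambda(\F)\ge c_3t.
\end{equation}
If $v<4q_0$, then $t\le m\le4q_0/\ee$, and \eqref{e8.2} is clear. Otherwise, set $m'\coloneqq\lfloor v/(4q_0)\rfloor$ and
$\ee'\coloneqq\ee/(8q_0)$, so that $\ee'm\le m'\le m/2$. We apply Theorem \ref{t7.1} with $\ee'$ and with petal size $m-m'$.
The corresponding sunflowers have kernels of size at least $m'\ge\ee'm$, and they leave at least $v\ge\ee'm$ points uncovered.
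Let $K=K(r,\ee')$.

If $\lambda(\F)>(m-m')/K$, then \eqref{e8.2} holds. If not, then by Theorem \ref{t7.1} and \eqref{e7.1} there is a tuple
$\mathbf{P}$ of $(m-m')$-sets with $d(\F_{\mathbf{P}})\ge e^{-K\lambda(\F)}$. The family $\F_{\mathbf{P}}$ consists of
$(\ell+m')$-subsets of a set of size $\ell+rm'+v$, and it contains no sunflower with kernel of size $\ell$.
Since $v\ge2q_0m'$, we may apply \eqref{e8.1} to it. This yields
\[ e^{-K\lambda(\F)}\le2^{-c_0\min\{\ell+1,m'\}/r}\le2^{-c_0\ee't/r}, \]
and \eqref{e8.2} follows.
\end{proof}

Let $\mu_p$ be the $p$-biased measure on the subsets of $[n]$. The next corollary is an analogue, for one family and $r$ petals,
of the subgaussian estimate in \cite{DK23}. For small kernels the exponent is linear in $\ell$.

\begin{cor} \label{c8.1}
For every $r\ge2$ and $0<\ee<1$ there is $c>0$ with the following property. Let $0<p<1$, and let $0\le\ell<pn$ be an integer with
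$\ell+r(pn-\ell)\le(1-\ee)n$. If a family $\F$ of subsets of $[n]$ contains no sunflower with $r$ petals and kernel of size
$\ell$, then
\[ \mu_p(\F)\le3\exp\Big(-c\min\Big\{\ell,\frac{(pn-\ell)^2}{pn}\Big\}\Big). \]
\end{cor}

\begin{proof}
Put $s\coloneqq\ee(pn-\ell)/(2r)$. By \eqref{e2.4}, the sets whose size differs from $pn$ by more than $s$ have total measure at most
$2e^{-s^2/(3pn)}$. If $|k-pn|\le s$, then $k-\ell\ge(pn-\ell)/2$ and $\ell+r(k-\ell)\le(1-\ee/2)n$. In particular,
$(k-\ell)/n\le\frac12$. By Theorem \ref{main}, the density of $\F$ in each such layer is at most
$2^{-c'\min\{\ell,(pn-\ell)/2\}}$, where $c'=c'(r,\ee)>0$. Since $pn-\ell\ge(pn-\ell)^2/(pn)$, the result follows.
\end{proof}

Taking $p=\frac12$ and $\ell=\lceil\frac n2-\frac n{4r}\rceil$, we recover the Erd\H{o}s--Szemer\'{e}di conjecture in qualitative
form, with the size of the kernel specified in advance.

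\section{Optimality} \label{sec9}

We continue to write $m\coloneqq k-\ell$.

\subsection{The lower bound in Theorem \ref{main}} \label{subsec9.1}

Suppose that $t=\ell+1$. In the family of all $k$-sets that contain $[\ell+1]$, every sunflower has a kernel of size greater
than $\ell$. The density of this family is $\prod_{i=0}^{\ell}\frac{k-i}{n-i}\ge(m/n)^t$.

Suppose that $t=m$. Each $k$-set meets exactly $\binom{k}{m}\binom{n-k}{m}$ other $k$-sets in $\ell$ points. Since $n\ge2m$,
\[ 1+\binom{k}{m}\binom{n-k}{m}\le2\Big(\frac{e^2n^2}{4m^2}\Big)^m\le\Big(\frac{2n}{m}\Big)^{2m}\le\Big(\frac nm\Big)^{4m}. \]
A greedy selection therefore gives a family of density at least $(m/n)^{4t}$ in which no two sets meet in exactly $\ell$ points.
This completes the proof of Theorem \ref{main}.

\subsection{The constant in the exponent} \label{subsec9.2}

For $k\ge2\ell+1$, the first construction suggests that $\alpha_r(n,k,\ell)\le(Cm/n)^{\ell+1}$ for some $C=C(r)$. We do not
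prove this, and it would imply the Erd\H{o}s--Rado conjecture, as the following construction of \cite{FF87} shows.
Let $\G$ be a family of $(\ell+1)$-subsets of a finite set $V$ that contains no sunflower. For $[n]\supseteq V$, let $\F$ consist of the
$k$-sets $F$ with $F\cap V\in\G$. The traces on $V$ of a sunflower in $\F$ must all coincide, so its kernel has more than $\ell$
points. With $k$ fixed and $n\to\infty$, we have $d(\F)\ge(1-o(1))\,|\G|\,(m/n)^{\ell+1}$. The suggested bound would thus give
$|\G|\le C^{\ell+1}$.

\subsection{Sunflowers that nearly cover the ground set} \label{subsec9.3}

Let $k$ be large, let $\ell\coloneqq\lfloor\sqrt k\rfloor$, and let $n$ be the even member of $\{\ell+rm,\ell+rm+1\}$. Let $\F$
consist of the $k$-sets that have more than $k/2+\ell$ points in $[n/2]$. A sunflower in $\F$ with kernel of size $\ell$ would cover
more than $r(k/2+\ell)-(r-1)\ell>n/2$ points of $[n/2]$, which is impossible. On the other hand, by the central limit theorem for the
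hypergeometric distribution, $d(\F)$ is bounded below by a positive constant that depends only on $r$, while $t$ tends to
infinity with $k$. So the upper bound in Theorem \ref{main} fails for $\ee=0$.

\end{document}
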